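\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\gld}{gl.dim}
\DeclareMathOperator{\ide}{id}
\newcommand{\ot}{\otimes}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Truncated extensions and global dimension]{Truncated polynomial extensions and the global dimension of noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 16E10; Secondary 16P40, 16S35, 16U20}
\keywords{Global dimension, simple modules, twisting maps, Ore localization}

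\begin{abstract}
We construct left and right noetherian rings of infinite global dimension whose simple modules all have projective dimension at most two. So the global dimension of a noetherian ring need not be the supremum of the projective dimensions of its simple modules, which answers a long standing question. We give two examples. The first is a non commutative truncated polynomial extension of a noetherian domain. The second is itself a domain, and exists over every field. Among prime rings the bound two cannot be lowered.
\end{abstract}

\maketitle

\section*{Introduction}
Let $R$ be a ring which is noetherian on both sides. By a theorem of Auslander \cite{A}, its left and right global dimensions agree and can be computed on cyclic modules. A basic question is whether simple modules suffice, that is, whether
\begin{equation}
\gld R=\sup\{\pd_R S: S\text{ is a simple left $R$-module}\}.\label{eqintro}
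\end{equation}
For commutative rings this is classical. Bhatwadekar \cite{Bh} and Goodearl \cite{G} proved~\eqref{eqintro} when $\gld R$ is finite, and Rainwater \cite{R} proved it when $R$ is fully bounded. It can fail for rings that are noetherian on one side only \cite{F}. The general case is one of the test problems in the Appendix of \cite{G-W}, and to our knowledge it has remained open. In this paper we show that~\eqref{eqintro} is false.

Our first example uses the work of Guccione, Guccione and Valqui \cite{G-G-V} on the twisted tensor products $A\ot_s k[y]/\langle y^n\rangle$, which they call non commutative truncated polynomial extensions of $A$. They describe the commutation of $y$ with $A$ by a family of maps, and they single out its constant term $\gamma\colon A\to A$, which is nilpotent. When the last nonzero power of $\gamma$ takes an invertible value, $A$ is free over $\ker\gamma$ (\cite[Theorem~2.10]{G-G-V}), and this produces matrix algebras (\cite[Proposition~3.6]{G-G-V}). We use this as a test of regularity. For $n=2$, an invertible value of $\gamma$ makes the extension a matrix algebra over $\ker\gamma$, while the absence of such a value forces infinite global dimension.

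Both examples are built in a family over a principal ideal domain $\cO$. At each maximal ideal of $\cO$ we invert suitable elements, which in the first example reduce to values of $\gamma$. This makes all the closed fibres hereditary, but leaves the generic fibre singular. The main difficulty is to ensure that no simple module lives on the generic fibre. We achieve this by alternating, along an infinite sequence of independent points, between two kinds of denominators that cannot both annihilate a nonzero module.

The general construction is Theorem~\ref{general}. Our main results are Theorems~\ref{truncated} and~\ref{domain}, each of which gives a prime noetherian ring $R$ such that
\begin{itemize}
\item[-] every simple left or right $R$-module has projective dimension at most $2$,
\item[-] some finitely generated $R$-module has infinite projective dimension,
\item[-] the Krull dimension of $R$ is $2$.
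\end{itemize}
In the first theorem $R$ is a truncated polynomial extension of a domain of characteristic two. In the second one $R$ is a domain, and it is an algebra over any prescribed field. By Proposition~\ref{sharp}, neither occurrence of the number $2$ can be replaced by $1$.

The two algebras that we localize are known. One is the ring of Zalesskii and Neroslavskii \cite{Z-N}. The other is a generalized Weyl algebra in the sense of Bavula \cite{Ba}, a quantum version of the primitive quotient of $U(\mathfrak{sl}_2)$ which Stafford \cite{S} showed to have infinite global dimension. The use of two hereditary overrings to cover such a quotient goes back to Hodges and Smith \cite{H-S}.

\smallskip

Throughout, $k$ is a field, $\ot$ means $\ot_k$, noetherian means left and right noetherian, and modules are left modules unless we say otherwise. For a $k$-algebra $D$ and a commutative $k$-algebra $F$ we write $D_F:=D\ot F$.

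\smallskip

The paper has four sections. Section~1 collects what we need about localization and about truncated extensions. Section~2 contains the general construction. In Section~3 we apply it to a truncated extension of a quantum torus, and in Section~4 to a subalgebra of that torus.

\section{Some preliminary facts}
We first recall standard properties of Ore localization and find the smallest cases in which~\eqref{eqintro} can fail. Then we put the freeness theorem of \cite{G-G-V} in homological form.

\subsection{General remarks}
By an {\em Ore set} we mean a multiplicatively closed set of non zero divisors that contains $1$ and satisfies both Ore conditions. Let $T$ be a noetherian ring, $\Sigma$ an Ore set of $T$ and $Q:=\Sigma^{-1}T$. We write $\fd$ for flat dimension. The following facts can be found in \cite[Chapters~2, 6 and~7]{M-R}, and will be used freely.

\begin{enumerate}
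\item The ring $Q$ is noetherian and flat over $T$ on both sides. Its global and Krull dimensions do not exceed those of $T$. If $T$ is prime or a domain, then so is $Q$.

\item The $Q$-modules are the $T$-modules $N$ on which the elements of $\Sigma$ act bijectively, and for them $\fd_TN=\fd_QN$.

\item The elements of a module $M$ that are killed by some element of $\Sigma$ form a submodule. We call $M$ {\em $\Sigma$-torsion} if this submodule is $M$. The kernel and the cokernel of $M\to\Sigma^{-1}M$ are $\Sigma$-torsion.

\item The global dimension of $T$ is the supremum of the flat dimensions of its modules. If $M\ne0$ is finitely generated, then $\pd M=\fd M$, and if this number $n$ is finite, then $\Ext^n_T(M,T)\ne0$.

\item If $\pi\in T$ is a central non zero divisor and $\pi M=0$, then $\pd_TM\le 1+\pd_{T/\pi T}M$.
\end{enumerate}

The next lemma is also well known.

\begin{lemma}\label{join}
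The multiplicative set $\Sigma$ generated by a family $(\Sigma_i)$ of Ore sets of $T$ is an Ore set. Every nonzero $\Sigma$-torsion module has a nonzero $\Sigma_i$-torsion submodule for some $i$.
\end{lemma}

\begin{proof}
Let $r\in T$ and $s=s_1\cdots s_l$, where each factor lies in some $\Sigma_i$. Choose $s'\in\Sigma$ and $r'\in T$ with $s'r=r's_l$. By induction on $l$ there is $s''\in\Sigma$ with $s''r'\in Ts_1\cdots s_{l-1}$, and then $s''s'r\in Ts$. The other Ore condition is symmetric. Finally, if $m\ne0$ and $sm=0$, then the last nonzero term of the sequence $m$, $s_lm$, $s_{l-1}s_lm,\dots$ is killed by one of the factors.
\end{proof}

\begin{proposition}\label{sharp}
Let $R$ be a prime noetherian ring and let $d$ be the right side of~\eqref{eqintro}. If $d\le1$, or if $R$ has Krull dimension at most $1$, then $\gld R=d$.
\end{proposition}

\begin{proof}
If $d=0$, then every maximal left ideal is a direct summand and $R$ is semisimple. Assume $d\ge1$. Every left ideal is a direct summand of an essential one. So it suffices to show that $M:=R/I$ has finite length whenever $I$ is essential. By Goldie's theorem $I$ contains a non zero divisor, so the Krull dimension of $M$ is smaller than that of $R$. This settles the second case.

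Suppose that $d=1$ and that $M$ has infinite length. Choose a chain $M=M_0\supset M_1\supset\cdots$ with simple factors $S_n:=M_n/M_{n+1}$. All these modules are torsion, so they have no nonzero maps to $R$. In particular $\pd S_n=1$, and the sequences
$$
0\to\Ext^1(M/M_n,R)\to\Ext^1(M/M_{n+1},R)\to\Ext^1(S_n,R)\to0
$$
are exact, with nonzero last term. Moreover $\Ext^1(M/M_n,R)$ embeds in $\Ext^1(M,R)$. We obtain a strictly increasing chain in the finitely generated right module $\Ext^1(M,R)$, which is impossible.
\end{proof}

\subsection{Truncated extensions of order two}
Put $C:=k[y]/\langle y^2\rangle$. Let $\alpha$ be an automorphism of a $k$-algebra $A$, and let $\gamma\colon A\to A$ be a linear map such that
$$
\gamma(ab)=\gamma(a)b+\alpha(a)\gamma(b),\qquad\gamma^2=0\qquad\text{and}\qquad\gamma\alpha+\alpha\gamma=0.
$$
By \cite[Example~1.8]{G-G-V}, these data define a twisted tensor product $T:=A\ot_sC$. Explicitly, $T=A\oplus Ay$, with $y^2=0$ and $ya=\gamma(a)+\alpha(a)y$. The kernel $B$ of $\gamma$ is a subalgebra, and $\gamma$ is right $B$-linear. We regard $A=T/Ty$ as a $T$-module, on which $y$ acts as $\gamma$.

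\begin{proposition}\label{test}
The following facts hold:
\begin{enumerate}
\item If $\gamma(x)$ is invertible for some $x\in A$, then $T\simeq M_2(B)$. If moreover $A$ is commutative, then $\gld T\le\gld A$.
\item If $1\notin\gamma(A)$, then $\pd_TA=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)\enspace The element $\gamma(x)$ and its inverse belong to $B$. Replacing $x$ by $x\gamma(x)^{-1}$ we can assume $\gamma(x)=1$. The decomposition $a=(a-x\gamma(a))+x\gamma(a)$ shows that $\{1,x\}$ is a basis of $A$ as a right $B$-module. This is the case $h=2$ of \cite[Theorem~2.10]{G-G-V}. The element $a+a'y$ sends $1$ to $a$ and $x$ to $ax+a'$. Hence the action gives an isomorphism $T\to\End(A_B)\simeq M_2(B)$.

If $A$ is commutative, then each $B$-module $N$ is a direct summand of $A\ot_BN$. Since $A$ is free over $B$, we get $\pd_BN\le\pd_A(A\ot_BN)\le\gld A$.

\smallskip

\noindent(2)\enspace As $\alpha$ is bijective, $T=A\oplus yA$ is a free left $C$-module. So, if $\pd_TA$ is finite, then $\pd_CA$ is finite and $A$ is free over $C$. This gives $\gamma(A)=\ker\gamma$, which contains $1$.
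\end{proof}

\begin{example}\label{involution}
Assume that $k$ has characteristic $2$ and that $\alpha^2=\ide$. Then $\gamma:=\alpha-\ide$ satisfies the conditions above. The element $g:=1+y$ satisfies $g^2=1$ and $ga=\alpha(a)g$. So $T$ is the skew group algebra $A\#\langle g\rangle$.
\end{example}

\subsection{The quantum torus}\label{torus}
Let $q\in k^{\times}$ be an element that is not a root of unity. The {\em quantum torus} is the algebra $A$ generated by $u^{\pm1}$ and $v^{\pm1}$, subject to $vu=q\,uv$. If $F$ is a commutative noetherian domain over $k$, then $A_F$ is a noetherian domain, since it is an iterated skew Laurent extension of $F$. If $F$ is a field, then $A_F$ is hereditary \cite{M-P}. In this case it has no nonzero finite dimensional modules, as one sees by taking determinants in the defining relation.

\section{A family of localizations}
Let $D$ be a $k$-algebra, and let $X$ and $Y$ be subsets of the polynomial ring $D[\tau]$. Given an element $c$ of a commutative $k$-algebra $F$, we let $X(c)$ denote the multiplicative subset of $D_F$ generated by the values at $\tau=c$ of the elements of $X$. We define $Y(c)$ in the same way. In this section we construct a counterexample to~\eqref{eqintro} from any triple $(D,X,Y)$ that satisfies five conditions. The first is

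\begin{itemize}
\item[A1)] {\em For each commutative noetherian domain $F$ over $k$ and each $c\in F$, the ring $D_F$ is noetherian, and $X(c)$ and $Y(c)$ are Ore sets of $D_F$.}
\end{itemize}

\noindent The others are required for every field extension $F$ of $k$:

\begin{itemize}
\item[A2)] {\em The rings $X(0)^{-1}D_F$ and $Y(0)^{-1}D_F$ are hereditary.}

\item[A3)] {\em If $c\in F$ is transcendental over $k$, then the elements of $X(0)$ act bijectively on every $X(c)$-torsion $D_F$-module. The same holds for $Y$.}

\item[A4)] {\em No nonzero left or right $D_F$-module is both $X(0)$-torsion and $Y(0)$-torsion.}

\item[A5)] {\em Some finitely generated $D_F$-module has infinite projective dimension.}
\end{itemize}

\smallskip

Let $t,\lambda_1,\lambda_2,\dots$ be indeterminates over $k$, and set
$$
L:=k(\lambda_1,\lambda_2,\dots),\qquad K:=L(t)\qquad\text{and}\qquad\pi_i:=t-\lambda_i.
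$$
Let $\cO\subset K$ be the ring of the rational functions of $t$ that have no pole at any $\lambda_i$. It is a localization of $L[t]$ whose maximal ideals are the $\pi_i\cO$. Thus $K$ is obtained from $\cO$ by inverting all the $\pi_i$, and evaluation at $\lambda_i$ identifies $\cO/\pi_i\cO$ with $L$.

Put $X_i:=X$ if $i$ is odd and $X_i:=Y$ if $i$ is even. Let $\Sigma$ be the multiplicative set generated by all the $X_i(\pi_i)$. By A1) and Lemma~\ref{join}, it is an Ore set of both $D_{\cO}$ and $D_K$. We define
\begin{equation}
R:=\Sigma^{-1}D_{\cO}.\label{defR}
\end{equation}
This ring is noetherian, and the $\pi_i$ are central non zero divisors in it. Inverting all of them gives the ring $R':=\Sigma^{-1}D_K$.

\begin{lemma}\label{closed}
For each $i$, the ring $R/\pi_iR$ is hereditary.
\end{lemma}

\begin{proof}
The image $\overline{\Sigma}$ of $\Sigma$ in $D_{\cO}/\pi_iD_{\cO}=D_L$ is generated by the sets $X_j(\lambda_i-\lambda_j)$, with $j\ge1$. So it is an Ore set, it contains $X_i(0)$, and $R/\pi_iR=\overline{\Sigma}^{-1}D_L$. Every module $N$ over this ring is therefore a module over $X_i(0)^{-1}D_L$. The flat dimensions of $N$ over these two rings are both equal to $\fd_{D_L}N$, and so they are at most $1$ by A2).
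\end{proof}

\begin{lemma}\label{generic}
Some finitely generated $R$-module has infinite projective dimension.
\end{lemma}

\begin{proof}
We first show that every $\Sigma$-torsion $D_K$-module has flat dimension at most $1$. By Lemma~\ref{join} and transfinite induction, such a module is the union of a continuous ascending chain of submodules, in which each factor is $X_i(\pi_i)$-torsion for some $i$. Since $\pi_i$ is transcendental over $k$, Condition~A3) makes this factor a module over $X_i(0)^{-1}D_K$. By A2), its flat dimension over $D_K$ is at most $1$. The claim follows, because $\Tor$ commutes with direct limits.

By A5) there is a finitely generated $D_K$-module $N$ of infinite flat dimension. The kernel and the cokernel of $N\to\Sigma^{-1}N$ have finite flat dimension. Hence $\Sigma^{-1}N$ has infinite flat dimension over $D_K$, and so also over $R'$. Let $M$ be the $R$-submodule spanned by finitely many generators of the $R'$-module $\Sigma^{-1}N$. Then $R'\ot_RM\simeq\Sigma^{-1}N$. As $R'$ is flat over $R$, we conclude that $\pd_RM=\infty$.
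\end{proof}

\begin{proposition}\label{simples}
Every simple left or right $R$-module is killed by some $\pi_i$.
\end{proposition}

\begin{proof}
We only use A1) and A4), which are left-right symmetric, so we can work with left modules. Suppose that $S$ is simple and that no $\pi_i$ kills it. Then each $\pi_i$ acts bijectively, and $S$ is a module over $R'$. Fix $0\ne z\in S$, let $I$ be its annihilator in $D_{\cO}$, and put $M:=D_{\cO}z\simeq D_{\cO}/I$. We have $\Sigma^{-1}M=S$, and therefore
$$
\Sigma^{-1}(M/\pi_iM)=S/\pi_iS=0\quad\text{for all $i$.}
$$
So, for each $i$, there is an element
\begin{equation}
w_i\in\Sigma\cap(I+\pi_iD_{\cO}).\label{wi}
\end{equation}
Let $a_1,\dots,a_r$ be generators of the left ideal $I$. After multiplying them by a unit of $\cO$, we can assume that they belong to $D\ot L_m[t]$, where $L_m:=k(\lambda_1,\dots,\lambda_m)$ and $m$ is large enough.

Fix $i>m$. Let $\phi\colon\cO\to K$ be the evaluation $\cO\to L$ at $t=\lambda_i$, followed by the $k$-embedding $L\to K$ that sends $\lambda_i$ to $t$ and fixes the other $\lambda_j$. Then $\phi$ is the identity on $L_m[t]$, and
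$$
\phi(\pi_i)=0\qquad\text{and}\qquad\phi(\pi_j)=\pi_j\quad\text{for $j\ne i$.}
$$
Consider the ring homomorphism $\Phi:=\ide\ot\phi\colon D_{\cO}\to D_K$. It fixes each $a_l$ and kills $\pi_i$. So~\eqref{wi} gives $\Phi(w_i)\in\sum_lD_Ka_l$, whence $\Phi(w_i)z=0$. On the other hand, $\Phi(w_i)$ belongs to the Ore set $\Sigma^{(i)}$ of $D_K$ generated by $X_i(0)$ and by the sets $X_j(\pi_j)$ with $j\ne i$. Consequently $N:=D_Kz$ is $\Sigma^{(i)}$-torsion.

The elements of the sets $X_j(\pi_j)$ are invertible in $R$, so they act injectively on $N\subseteq S$. By Lemma~\ref{join}, every nonzero submodule of $N$ has a nonzero $X_i(0)$-torsion submodule.

This holds for all $i>m$, and $N$ does not depend on $i$. Taking $i$ odd, we find a nonzero $X(0)$-torsion submodule of $N$. Taking $i$ even, we find inside it a nonzero $Y(0)$-torsion submodule. This contradicts A4).
\end{proof}

\begin{theorem}\label{general}
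If $(D,X,Y)$ satisfies A1)--A5), then the noetherian ring $R$ defined in~\eqref{defR} has the following properties:
\begin{enumerate}
\item Every simple left or right $R$-module has projective dimension at most $2$.
\item Some finitely generated $R$-module has infinite projective dimension. In particular $\gld R=\infty$.
\item If $D_{\cO}$ is prime, then $R$ is prime and has Krull dimension $2$.
\end{enumerate}
\end{theorem}

\begin{proof}
A simple module $S$ is killed by some $\pi_i$, by Proposition~\ref{simples}. Hence, by Lemma~\ref{closed},
$$
\pd_RS\le1+\pd_{R/\pi_iR}S\le2.
$$
Item~(2) is Lemma~\ref{generic}.

We prove~(3). By A4), if $I\subsetneq I'$ are left ideals of $D_L$, then the inclusion remains strict after localizing at $X(0)$ or after localizing at $Y(0)$. Both localized rings are hereditary and noetherian, and so they have Krull dimension at most $1$ (see \cite[Chapter~6]{M-R}). Hence the same is true of $D_L$. Since $R$ is obtained from $D_L[t]$ by localization, its Krull dimension is at most $2$. It cannot be smaller, by (1), (2) and Proposition~\ref{sharp}. The argument on the right side is the same.
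\end{proof}

\begin{remark}
Let $P$ be a finitely generated second syzygy of the module in item~(2). Then $P$ is not projective, although $\Tor_n^R(S,P)=0$ for all $n\ge1$ and all simple right modules $S$. So simple modules do not even detect the projectivity of finitely generated $R$-modules.
\end{remark}

\section{Truncated extensions with $1\notin\gamma(A)$}
In this section $k$ has characteristic $2$ and $A$ is the quantum torus of Subsection~\ref{torus}. For instance, we can take $k:=\mathbb{F}_2(q)$. Let $\alpha$ be the automorphism of $A$ that inverts $u$ and $v$, and let
$$
D:=A\ot_sC=A\#\langle g\rangle
$$
be the truncated extension of Example~\ref{involution}. We take
$$
X:=\{q^nu^{\pm2}-1-\tau:n\in\mathbb{Z}\}\qquad\text{and}\qquad Y:=\{q^nv^{\pm2}-1-\tau:n\in\mathbb{Z}\}.
$$
The automorphism of $D$ given by $u\mapsto v$, $v\mapsto u^{-1}$ and $g\mapsto g$ carries $X$ to $Y$. So it is enough to check A1), A2) and A3) for $X$.

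The elements $v$ and $g$ generate an infinite dihedral group $\Gamma$, and
$$
D_F=F[u^{\pm1}]\#\Gamma,\qquad\text{where}\quad vuv^{-1}=qu\quad\text{and}\quad gug^{-1}=u^{-1}.
$$

\begin{lemma}\label{easy}
The triple $(D,X,Y)$ satisfies A1), A3), A4) and A5). Moreover, $D_F$ is prime for every commutative domain $F$ over $k$.
\end{lemma}

\begin{proof}
A1)\enspace The ring $D_F$ is finitely generated over $A_F$ on both sides, and so it is noetherian. The set $X(c)$ consists of nonzero elements of the domain $F[u^{\pm1}]$, over which $D_F$ is free on both sides. Hence its elements are not zero divisors. It is also stable under $\Gamma$. Given $p\in X(c)$ and $z=\sum_hz_hh$ with $z_h\in F[u^{\pm1}]$, let $p'$ be the product of the elements $hph^{-1}$ with $z_h\ne0$. Then $p'z\in D_Fp$. The other Ore condition is similar.

\smallskip

\noindent A3)\enspace Modulo a generator of $X(0)$, the element $u^2$ becomes a power of $q$, and so each generator of $X(c)$ becomes a nonzero scalar $q^l-1-c$. Therefore any $p_0\in X(0)$ and $p\in X(c)$ generate the unit ideal of $F[u^{\pm1}]$. If $pm=0$, then $p_0$ acts bijectively on $F[u^{\pm1}]m$. So $p_0$ acts bijectively on every $X(c)$-torsion module.

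\smallskip

\noindent A4)\enspace On a module that is torsion for both sets, $F[u^{\pm1}]$ and $F[v^{\pm1}]$ act locally finitely. Then $A_Fm=F[u^{\pm1}]F[v^{\pm1}]m$ is finite dimensional for each element $m$, and so $m=0$. The proof for right modules is the same.

\smallskip

\noindent A5)\enspace We have $\gamma(u^iv^j)=u^{-i}v^{-j}-u^iv^j$. Hence the elements of $\gamma(A_F)$ have zero constant term, and Proposition~\ref{test}(2) applies.

\smallskip

Finally, let $J$ be a nonzero ideal of $D_F$. Take a nonzero element of $J$ whose support in $\Gamma$ has minimal size and contains $1$. Its commutator with $u$ has smaller support, and so it vanishes. Since no element of $\Gamma\setminus\{1\}$ fixes $u$, the chosen element belongs to $F[u^{\pm1}]$. Thus every nonzero ideal meets this domain nontrivially, and $D_F$ is prime.
\end{proof}

\begin{proposition}\label{chart}
The triple $(D,X,Y)$ satisfies A2).
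\end{proposition}

\begin{proof}
Let $E:=X(0)^{-1}F[u^{\pm1}]$, which is a principal ideal domain, and let $D':=X(0)^{-1}D_F=E\#\Gamma$. The group $\Gamma$ is the free product of the subgroups $G_1$ and $G_2$ generated by the involutions $g_1:=g$ and $g_2:=vg$.

By Example~\ref{involution}, the ring $T_j:=E\#G_j$ is a truncated extension of $E$, with associated map $\gamma_j(a)=g_jag_j^{-1}-a$. The elements
$$
\gamma_1(u)=u^{-1}(1-u^2)\qquad\text{and}\qquad\gamma_2(u)=q^{-1}u^{-1}(1-qu^2)
$$
are invertible in $E$. By Proposition~\ref{test}(1), we have $\gld T_j\le1$.

Let $M$ be a nonzero finitely generated $D'$-module. The cellular chain complex of the real line, with its usual action of $\Gamma$, gives a $\mathbb{Z}$-split exact sequence
$$
0\to\mathbb{Z}[\Gamma]\to\mathbb{Z}[\Gamma/G_1]\oplus\mathbb{Z}[\Gamma/G_2]\to\mathbb{Z}\to0.
$$
Tensor it with $M$, letting $\Gamma$ act diagonally and $E$ act on $M$. We obtain an exact sequence of $D'$-modules
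$$
0\to D'\ot_EM\to(D'\ot_{T_1}M)\oplus(D'\ot_{T_2}M)\to M\to0.
$$
Since $D'$ is free over $E$, $T_1$ and $T_2$, the first two terms have projective dimension at most $1$. So $n:=\pd_{D'}M$ is finite, and $\Ext^n_{D'}(M,D')\ne0$.

Now $D'=A'\#\langle g\rangle$, where $A':=X(0)^{-1}A_F$ is hereditary. As $\langle g\rangle$ is finite, $D'\simeq\Hom_{A'}(D',A')$ as left $D'$-modules. Hence
$$
\Ext^n_{A'}(M,A')\simeq\Ext^n_{D'}(M,D')\ne0,
$$
and therefore $n\le1$.
\end{proof}

\begin{theorem}\label{truncated}
There is a noetherian domain $\widetilde{A}$ of global dimension at most $2$, and a non commutative truncated polynomial extension
$$
R=\widetilde{A}\ot_sk[y]/\langle y^2\rangle,
$$
such that $R$ is a prime noetherian ring of Krull dimension $2$ and infinite global dimension, and every simple left or right $R$-module has projective dimension at most $2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{easy} and Proposition~\ref{chart}, Theorem~\ref{general} applies to $(D,X,Y)$. The argument given for A1) also shows that $X(c)$ and $Y(c)$ are $\alpha$-stable Ore sets of $A_{\cO}$. Hence so is $\Sigma$, and $R=\widetilde{A}\#\langle g\rangle$ with $\widetilde{A}:=\Sigma^{-1}A_{\cO}$. This ring is obtained by localization from the domain $A_L[t]$, which has global dimension $2$.
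\end{proof}

\section{Noetherian domains}
The ring of Theorem~\ref{truncated} has nilpotent elements and characteristic two. We now remove both restrictions. The twisting map is no longer needed, and the algebra $k[y]/\langle y^2\rangle$ appears instead as a ring of endomorphisms of a module.

Let $k$ have arbitrary characteristic, let $A$ be the quantum torus of Subsection~\ref{torus}, and put
$$
\omega(u):=u-2+u^{-1}=u^{-1}(u-1)^2.
$$
Let $D$ be the subalgebra of $A$ generated by $u^{\pm1}$, $e:=v$ and $f:=\omega(u)v^{-1}$. Then
\begin{equation}
eu=q\,ue,\qquad uf=q\,fu,\qquad fe=\omega(u)\qquad\text{and}\qquad ef=\omega(qu).\label{relations}
\end{equation}
These relations show that $D$ is spanned by the elements $u^ie^n$ with $n>0$ and $f^nu^i$ with $n\ge0$, which are linearly independent in $A$. So~\eqref{relations} is a presentation of $D$. It follows that $D$ has an automorphism that exchanges $e$ with $f$ and sends $u$ to $q^{-1}u^{-1}$, and an anti-automorphism that exchanges $e$ with $f$ and fixes $u$.

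We take
$$
X:=\{e-q^n\tau:n\in\mathbb{Z}\}\qquad\text{and}\qquad Y:=\{f-q^n\tau:n\in\mathbb{Z}\}.
$$
By the two symmetries, it suffices to check A1), A2) and A3) for $X$, and to check the Ore condition and A4) on one side.

\begin{lemma}\label{ore}
The triple $(D,X,Y)$ satisfies A1), A2) and A3).
\end{lemma}

\begin{proof}
A1)\enspace The ring $D_F\subseteq A_F$ is a domain. Filter it by giving degree $0$ to $F[u^{\pm1}]$ and degree $1$ to $e$ and $f$. The associated graded ring is a quotient of an iterated skew polynomial extension of $F[u^{\pm1}]$, so $D_F$ is noetherian.

Consider the elements $r\in D_F$ such that, for each $p\in X(c)$, there is $p'\in X(c)$ with $p'r\in D_Fp$. Since $X(c)$ is commutative, they form a subring, which contains $F$ and $e$. We must show that it contains $u^{\pm1}$ and $f$. Given $p=\prod_l(e-q^{n_l}c)$, put
$$
p'(e):=\prod_l\prod_{j=-1}^{1}(e-q^{n_l+j}c)^2.
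$$
Then $p^2$ divides $p'(q^je)$ in $F[e]$ for $j=-1,0,1$. Hence $p'u^{\pm1}=u^{\pm1}p'(q^{\pm1}e)\in D_Fp$. Computing in $A_F$, we also find
$$
p'f=fp'+u\,w_1+u^{-1}w_{-1},\qquad\text{where}\quad w_j:=\frac{p'(q^je)-p'(e)}{e}\in F[e].
$$
We know that $p^2$ divides $ew_j$. Since either $p(0)\ne0$ or $p$ is a power of $e$, it follows that $p$ divides $w_j$. So $p'f\in D_Fp$.

\smallskip

\noindent A2)\enspace The set $X(0)$ consists of the powers of $e$, and $X(0)^{-1}D_F=A_F$.

\smallskip

\noindent A3)\enspace If $c\ne0$, then $e$ and any element of $X(c)$ generate the unit ideal of $F[e]$. We conclude as in Lemma~\ref{easy}.
\end{proof}

\begin{lemma}\label{verma}
The triple $(D,X,Y)$ satisfies A4) and A5).
\end{lemma}

\begin{proof}
Let $m$ be an element of a $D_F$-module such that $em=0$ and $um=m$. By~\eqref{relations},
\begin{equation}
uf^nm=q^nf^nm\qquad\text{and}\qquad ef^{n+1}m=\omega(q^{n+1})f^nm\quad\text{for $n\ge0$.}\label{lowering}
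\end{equation}
The scalars $\omega(q^{n+1})$ are nonzero, because $q$ is not a root of unity.

\smallskip

\noindent A4)\enspace Let $M\ne0$ be a module on which $e$ acts locally nilpotently. The kernel of $e$ on $M$ is nonzero, stable under $u$, and killed by $fe=\omega(u)$. So it contains an element $m\ne0$ with $um=m$. By~\eqref{lowering} we have $f^nm\ne0$ for all $n$, and $M$ is not $Y(0)$-torsion.

\smallskip

\noindent A5)\enspace Let $P:=D_F/D_Fe$. Right multiplication by $u$ preserves $D_Fe$. Using the basis of $D$, we see that the classes of the $f^n$, with $n\ge0$, form a basis of $P$ as a right module over
$$
F[u^{\pm1}]/\langle\omega(u)\rangle=F[y]/\langle y^2\rangle,\qquad\text{where $y:=u-1$.}
$$
So the cyclic module $V:=P/Py$ has an $F$-basis $(f^nm)_{n\ge0}$, with $em=0$ and $um=m$, and there is an exact sequence
\begin{equation}
0\to V\to P\to V\to0.\label{periodic}
\end{equation}
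By~\eqref{lowering}, the action of $e$ on $V$ is surjective, with kernel $Fm$. Right multiplication by $e$ on $D_F$ gives a free resolution of $P$ of length one. Hence $\Hom(P,V)\simeq F$ and $\Ext^n(P,V)=0$ for $n>0$.

Apply $\Hom(-,V)$ to~\eqref{periodic}. The injection $\Hom(V,V)\to\Hom(P,V)$ has nonzero source and one dimensional target, so it is bijective. Therefore all the connecting maps $\Ext^n(V,V)\to\Ext^{n+1}(V,V)$, with $n\ge0$, are bijective. Thus $\Ext^n(V,V)\ne0$ for all $n$, and $\pd V=\infty$.
\end{proof}

\begin{theorem}\label{domain}
Over every field $k_0$ there is an algebra $R$ which is a noetherian domain of Krull dimension $2$, such that every simple left or right $R$-module has projective dimension at most $2$, while some finitely generated $R$-module has infinite projective dimension. In particular, equality~\eqref{eqintro} fails for $R$.
\end{theorem}

\begin{proof}
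Take $k:=k_0(q)$, where $q$ is an indeterminate. By Lemmas~\ref{ore} and~\ref{verma}, Theorem~\ref{general} applies to $(D,X,Y)$. The resulting ring is the localization of the domain $D_{\cO}$ at the multiplicative set generated by the elements
$$
e-q^n(t-\lambda_{2i-1})\qquad\text{and}\qquad f-q^n(t-\lambda_{2i}),
$$
with $n\in\mathbb{Z}$ and $i\ge1$. Hence it is a domain.
\end{proof}

\end{document}
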